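\documentclass[a4paper,12pt]{amsart}
\usepackage{times,a4wide,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Joint versus single-copy measurements]{A quantum test on $k$ copies is worth \\ $N^{1-1/k}$ single-copy measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Quantum memory, single-copy measurements, quantum state testing, classical shadows, random projections}

\begin{abstract}
The acceptance probability of a joint measurement on $k$ copies of an $N$-dimensional quantum state can always be estimated by measuring $O_k(N)$ copies one at a time. We determine how much of this overhead is needed to test a known state against an arbitrary family of alternatives: for $2\le k\le c\log N$, the worst case number of single-copy measurements lies between $cN^{1-1/k}$ and $CkN^{1-1/k}$. The upper bound is achieved in two rounds, and the lower bound holds for all adaptive protocols. We also show that the expectation of any $k$-copy observable of norm at most one can be estimated from $O_k(N^{1-1/(2k-1)}\log N)$ single-copy measurements. Thus, for every $\eps>0$, a bounded number of jointly measured copies can replace $N^{1-\eps}$ single-copy measurements, but it can never replace order $N$ of them.
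\end{abstract}

\maketitle

\section{Introduction and statement of results}

In 2001, Buhrman, Cleve, Watrous, and de Wolf \cite{BCWW} used what is now known as the swap test. Applied to two copies of a state $\rho$ on $\C^N$, it accepts with probability $(1+\tr\rho^2)/2$, so a few repetitions tell a pure state from the maximally mixed state $I/N$. Twenty years later, it was shown \cite{ACQ,CCHL} that this task is hard if the copies must be measured one at a time; the number of copies needed is then of order $\sqrt N$. For the estimation of all Pauli observables, the single-copy cost is even at least of order $N$, but here the joint protocol uses about $\log N$ copies \cite{HKP21,CCHL}.

These results raise the question of how large the advantage of a joint measurement on a bounded number of copies can be. Aaronson and Ambainis \cite{AA} asked the corresponding question for query algorithms. For $t$ quantum queries, the exponent $1-1/(2t)$ was obtained by Bravyi, Gosset, Grier, and Schaeffer \cite{BGGS} and shown to be optimal in \cite{BS,SSW}.

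To state the problem for copies of a state, we call a procedure a \emph{single-copy protocol} if it applies an arbitrary measurement (POVM) to each copy separately. The choice of measurement may depend on earlier outcomes and on internal randomness. We count only the number of copies and put no restriction on computation. A procedure \emph{distinguishes} a family of states $\FF_0$ from a family $\FF_1$ if it accepts every state in $\FF_0$ with probability at most $1/3$ and every state in $\FF_1$ with probability at least $2/3$. We let $T^*(k,N)$ be the least $T$ with the following property: any two families of states on $\C^N$ that can be distinguished by a joint measurement on $k$ copies can also be distinguished by a single-copy protocol using $T$ copies. We define $T(k,N)$ in the same way, but with $\FF_0$ consisting of one state. This is the many-versus-one problem, through which the lower bounds in \cite{CCHL} are proved.

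The classical shadows of Huang, Kueng, and Preskill \cite{HKP20} give
\[
T(k,N)\le T^*(k,N)\le C_kN,
\]
and to our knowledge no general bound $o(N)$ has been published for any $k\ge2$. The known lower bounds come from particular tasks. The replica hierarchies of \cite{CCHL2,NTGK,YLD} also apply to protocols that measure several copies at once; the bound of Ye, Liu, and Deng \cite{YLD}, for instance, is of order $\sqrt N$. For estimating the moment $\tr\rho^k$ to a small constant accuracy, a lower bound of order $N^{1-1/k}$ was proved by Li et al.\ \cite{LCQYZ} for protocols using one basis, and by Z.~Liu \cite{Liu} for all nonadaptive protocols. Liu also treated adaptive protocols, which estimate high moments with fewer copies.

Our main result identifies the exponent for adaptive protocols and arbitrary tests.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that
\[
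cN^{1-1/k}\le T(k,N)\le CkN^{1-1/k}
\]
whenever $2\le k\le c\log N$.
\end{theorem}

In particular, $T(k,N)$ is of exact order $N^{1-1/k}$ for every fixed $k$. Each half of Theorem~\ref{main} follows from a more precise statement. We write $\|\cdot\|$ for the operator norm, and for a Hermitian operator $O$ on $(\C^N)^{\otimes k}$ we set
\[
p_O(\rho)=\tr\bigl(O\rho^{\otimes k}\bigr).
\]

\begin{theorem}\label{upper}
Let $k\ge2$, $\|O\|\le1$, and $0<\eps\le1$, and let $\tau$ be a state on $\C^N$. There is a single-copy protocol with two rounds of measurements that distinguishes $\tau$ from the family of all $\rho$ with $|p_O(\rho)-p_O(\tau)|\ge\eps$ and uses at most
\[
CkN^{1-1/k}\eps^{-2/k}+C^k\eps^{-2}
\]
copies, where $C$ is an absolute constant.
\end{theorem}

Taking $\eps=1/3$ and letting $O$ be the accepting operator of the joint measurement, we get the upper bound in Theorem~\ref{main}, because $C^k\le\sqrt N$ when $k\le c\log N$. The extremal example is a list of $N$ states of equal rank.

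\begin{theorem}\label{lower}
For all integers $1\le r\le N$ there are orthogonal projections $P_1,\dots,P_N$ of rank $r$ on $\C^N$ such that every single-copy protocol that distinguishes $I/N$ from $\{P_1/r,\dots,P_N/r\}$ uses at least $cr$ copies, where $c>0$ is an absolute constant.
\end{theorem}

To deduce the lower bound in Theorem~\ref{main}, let $N\ge3$ and $k\ge2$, and choose $r=\lfloor3^{-1/k}N^{1-1/k}\rfloor\ge1$. The ranges of the projections $P_j^{\otimes k}$ span a subspace of dimension at most $Nr^k\le N^k/3$. The measurement that projects onto this subspace accepts $(P_j/r)^{\otimes k}$ with certainty and $(I/N)^{\otimes k}$ with probability at most $1/3$. Hence $T(k,N)\ge cr$.

The protocol behind Theorem~\ref{upper} relies on one of the two hypotheses being a known state. A longer argument removes this assumption, at some cost in the exponent.

\begin{theorem}\label{estimate}
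Let $k,N\ge2$, $\|O\|\le1$, and $0<\eps\le1$. There is a single-copy protocol that uses at most
\[
C_k\,\eps^{-4}N^{1-\frac1{2k-1}}\log N
\]
copies and whose output $Z$ satisfies $\E\,(Z-p_O(\rho))^2\le\eps^2$ for every state $\rho$ on $\C^N$. The constant $C_k$ depends only on $k$.
\end{theorem}

Chebyshev's inequality and the lower bound above now give the following.

\begin{corollary}\label{general}
For $k\ge2$ and $N\ge3$, we have
\[
cN^{1-\frac1k}\le T^*(k,N)\le C_kN^{1-\frac1{2k-1}}\log N.
\]
\end{corollary}

So no promise problem on states can be solved with a bounded number of jointly measured copies and yet require order $N$ single-copy measurements, while every exponent less than $1$ is exceeded. We have not closed the gap between the two exponents in Corollary~\ref{general}, nor the factor $k$ in Theorem~\ref{main}.

Several of our tools are borrowed. Both protocols start from classical shadows \cite{HKP20}. Replacing $k-1$ factors in turn by unbiased estimates, each of which multiplies a second moment by about $N/m$ when $m$ samples are used, parallels the simulation of query algorithms in \cite{BGGS}. Singling out one variable while the others are estimated in $L^2$, with constants of the form $C^k$ that disappear under a $k$th root, is familiar from the Bohnenblust--Hille inequality \cite{DFOOS}. The lower bound uses the likelihood ratio method for adaptive protocols, as developed in \cite{CCHL,CGY}.

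\section{Preliminaries on partial traces and classical shadows}

Throughout, $C$ denotes absolute constants and $C_k$ constants depending only on $k$; their values may change from line to line. We set $\HH=\C^N$ and write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Measuring a Hermitian operator $L$ on a copy of $\rho$ yields a real random variable with mean $\tr\rho L$ and second moment $\tr\rho L^2$.

For a finite set $J$, whose elements we call slots, $\HH^J$ denotes the tensor product of copies of $\HH$ indexed by $J$. If $B$ is Hermitian on $\HH^J$ and $X$ is Hermitian on $\HH^U$ with $U\subset J$, then we put
\[
B[X]=\tr_U\bigl(B(X\otimes I)\bigr).
\]
This is the Hermitian operator on $\HH^{J\setminus U}$ determined by $\tr(B[X]Y)=\tr(B(X\otimes Y))$. The map $B\mapsto B[X]$ preserves order when $X\ge0$. If $\sigma$ is a state, then $B\mapsto B[\sigma]$ is unital and completely positive, whence
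\begin{equation}\label{kadison}
\|B[\sigma]\|\le\|B\|\qquad\text{and}\qquad B[\sigma]^2\le B^2[\sigma].
\end{equation}

Let $\gamma$ be the standard complex Gaussian measure on $\HH$. Since $\int gg^*\,d\gamma(g)=I$, the formula $gg^*\,d\gamma(g)$ defines a measurement, and its outcome on $\rho$ has density $g^*\rho g$ with respect to $\gamma$. By Wick's formula, this outcome satisfies $\E(gg^*-I)=\rho$ and
\[
\E\bigl(\tr A(gg^*-I)\bigr)^2=\|A\|_2^2+2\tr\rho A^2\le3\|A\|_2^2
\]
for every Hermitian $A$. We fix a positive integer $m$ and call the average $\hat\rho$ of $gg^*-I$ over $m$ copies a \emph{shadow}. Its error $e=\hat\rho-\rho$ is centered, and
\begin{equation}\label{shadow}
\E(\tr Ae)^2\le\theta\|A\|_2^2,\qquad\text{where }\theta=3/m.
\end{equation}

We will also use artificial noise, which costs no copies. Let $(F_\alpha)$ be an orthonormal basis of the real Hilbert space of Hermitian operators on $\HH$, and set $G=\sqrt\theta\sum_\alpha z_\alpha F_\alpha$ with independent standard normal variables $z_\alpha$. Then $\tr AG$ is normal with mean $0$ and variance $\theta\|A\|_2^2$.

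Each slot $i$ receives its own shadow $\hat\rho_i=\rho+e_i$ and its own noise $G_i$, all independent. For a set of slots $S$, we write $\hat\rho_S$, $e_S$, and $G_S$ for the corresponding tensor products, and $\rho^S$ for the tensor power of $\rho$. The covariance operator of a tensor product of independent centered vectors is the tensor product of their covariance operators. Therefore
\begin{equation}\label{compare}
\E(\tr Ae_S)^2\le\theta^{|S|}\|A\|_2^2=\E(\tr AG_S)^2
\end{equation}
for every Hermitian $A$ on $\HH^S$.

The following estimate accounts for the exponent in Theorem~\ref{upper}: an estimated slot costs a factor of order $N/m$, and a slot that is left open costs nothing.

\begin{lemma}\label{second}
Let $B$ be Hermitian on $\HH^J$ and $U\subset J$. Let $X_i$, $i\in U$, be independent centered random Hermitian operators on $\HH$ such that $\E(\tr AX_i)^2\le t\|A\|_2^2$ for all Hermitian $A$. Then $\E\,B[X_i]^2\le tN\|B\|^2I$ for each $i\in U$, and
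\[
\E\,B\Bigl[\bigotimes_{i\in U}(\rho+X_i)\Bigr]^2\le(1+tN)^{|U|}\,\|B\|^2\,I
\]
for every state $\rho$.
\end{lemma}

\begin{proof}
Splitting $A$ into real and imaginary parts, we see that $\E|\tr AX_i|^2\le t\|A\|_2^2$ for all $A$. Fix a vector $w$ and an orthonormal basis $(v_a)$ in $\HH^{J\setminus\{i\}}$, and put $A_a=(I\otimes v_a^*)B(I\otimes w)$. Then $\langle v_a,B[X_i]w\rangle=\tr A_aX_i$, and so
\[
\E\,|B[X_i]w|^2\le t\sum_a\|A_a\|_2^2=t\,\langle w,B^2[I]w\rangle,
\]
where the identity is inserted in slot $i$. Thus $\E\,B[X_i]^2\le tB^2[I]$, which gives the first assertion. Since $X_i$ is centered, \eqref{kadison} yields
\[
\E\,B[\rho+X_i]^2=B[\rho]^2+\E\,B[X_i]^2\le B^2[\rho+tI].
\]
We apply this inequality to one slot after another. As $\rho+tI$ is positive with trace $1+tN$, the second assertion follows.
\end{proof}

\section{Proof of Theorem~\ref{upper}}

The statistic that we use may have a large variance under the alternative. We will only need to know that it is unlikely to be much smaller than its mean, and the artificial noise is added to ensure this. In the next lemma, $0^{-1/2}=\infty$.

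\begin{lemma}\label{small}
There is an absolute constant $C_0\ge1$ such that
\[
\E\,|\psi(\hat\rho+G)|^{-1/2}\le C_0\,|\psi(\rho)|^{-1/2}
\]
for every real affine function $\psi$ on the Hermitian operators on $\HH$.
\end{lemma}

\begin{proof}
If $z$ is standard normal, $b\in\RR$, and $v>0$, then
\begin{equation}\label{gauss}
\E\,|b+vz|^{-1/2}\le C\max(|b|,v)^{-1/2}.
\end{equation}
Indeed, we may assume that $v=1$. The left-hand side is then bounded because $z$ has a bounded density. For $|b|\ge1$, the region $|b+z|\ge|b|/2$ contributes at most $(2/|b|)^{1/2}$, and its complement contributes at most $C|b|^{1/2}e^{-b^2/8}$.

Write $\psi(X)=a+\tr AX$ with $A$ Hermitian. We may assume that $A\ne0$ and $\psi(\rho)\neq0$. Set $b=\psi(\hat\rho)$, $v=\sqrt\theta\,\|A\|_2$, and $w=|\tr Ae|/v$. Then $\E w^2\le1$ by \eqref{shadow}, and
\[
|\psi(\rho)|\le|b|+vw\le(1+w)\max(|b|,v).
\]
Applying \eqref{gauss} conditionally on $\hat\rho$, we obtain
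\[
\E\,|\psi(\hat\rho+G)|^{-1/2}\le C\,|\psi(\rho)|^{-1/2}\,\E(1+w)^{1/2}\le\sqrt2\,C\,|\psi(\rho)|^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
In the first round, we take $k-1$ shadows and form $\xi_i=\hat\rho_i+G_i$ for $i=1,\dots,k-1$. Let $B_i$ be the operator on $\HH$ obtained from $O$ by inserting $\xi_1,\dots,\xi_{i-1}$ in the first $i-1$ slots and $\tau$ in the last $k-i$ slots, and put $B=B_1+\dots+B_k$. In the second round, we measure $B$ on $n$ new copies. We let $Z$ be the average of the outcomes minus $\tr\tau B$, and we accept if $|Z|\ge\eta/2$, where
\[
\eta=\frac{\eps}{36\,C_0^{2k-2}}.
\]

Given the first round, the mean of $Z$ is
\[
\Phi=\tr(\rho-\tau)B=\sum_{i=1}^k\tr O\bigl(\xi_1\otimes\dots\otimes\xi_{i-1}\otimes(\rho-\tau)\otimes\tau^{\otimes(k-i)}\bigr),
\]
and its variance is at most $\tr(\rho B^2)/n$. We have $B^2\le k\sum_iB_i^2$. Hence \eqref{kadison} and Lemma~\ref{second}, with $X_i=e_i+G_i$ and $t=2\theta$, show that
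\[
\E(Z-\Phi)^2\le\frac{k^2}{n}\Bigl(1+\frac{6N}m\Bigr)^{k-1}
\]
for every $\rho$. If we choose $n=\lceil24k^2\eta^{-2}(1+6N/m)^{k-1}\rceil$, then
\begin{equation}\label{noise}
\PP\bigl(|Z-\Phi|\ge\eta/2\bigr)\le1/6.
\end{equation}

If $\rho=\tau$, then $\Phi=0$, and by \eqref{noise} we accept with probability at most $1/6$. Suppose next that $|p_O(\rho)-p_O(\tau)|\ge\eps$. As a function of $\xi_1,\dots,\xi_{k-1}$, the quantity $\Phi$ is affine in each variable. When all the variables equal $\rho$, the sum telescopes to $p_O(\rho)-p_O(\tau)$. So $k-1$ applications of Lemma~\ref{small} give $\E|\Phi|^{-1/2}\le C_0^{k-1}\eps^{-1/2}$, and therefore
\[
\PP(|\Phi|\le\eta)\le C_0^{k-1}(\eta/\eps)^{1/2}=1/6.
\]
In view of \eqref{noise}, we accept with probability at least $2/3$.

It remains to count the copies. There is an absolute constant $C_1\ge1$ such that
\[
n\le C_1^k\eps^{-2}\max(1,N/m)^{k-1}.
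\]
We take $m=\lceil C_1N^{1-1/k}\eps^{-2/k}\rceil$. Then $C_1^k\eps^{-2}(N/m)^{k-1}\le m$, so the total $(k-1)m+n$ is at most $km+C_1^k\eps^{-2}$.
\end{proof}

\section{Proof of Theorem~\ref{lower}}

In this section we set
\[
s=N/r,\qquad A_j=sP_j-I,\qquad\varphi(x)=\min(x^2,|x|).
\]
The first of our two lemmas limits what one measurement outcome can reveal about the whole list.

\begin{lemma}\label{list}
The projections $P_1,\dots,P_N$ of rank $r$ can be chosen so that
\[
\sum_{j=1}^N\varphi(\tr\sigma A_j)\le56^2s
\]
for every state $\sigma$.
\end{lemma}

\begin{proof}
We choose the ranges of the $P_j$ independently and uniformly at random. For a fixed unit vector $u$, the variable $\langle u,P_ju\rangle$ has the same law as $\beta=\Gamma/|g|^2$, where $g$ has law $\gamma$ and $\Gamma=|g_1|^2+\dots+|g_r|^2$. Since $\beta$ is independent of $|g|$, we have $\E(\Gamma\mid\beta)=N\beta$. Jensen's inequality thus gives
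\[
\E\,e^{\lambda r\langle u,A_ju\rangle}=\E\,e^{\lambda(N\beta-r)}\le\E\,e^{\lambda(\Gamma-r)}=(1-\lambda)^{-r}e^{-\lambda r}\le e^{r\lambda^2}
\]
for $|\lambda|\le1/2$. Consider the symmetric convex body
\[
\KK=\Bigl\{a\in\RR^N:\ \max_j|a_j|\le1,\ \ \sum_ja_j^2\le s\Bigr\}.
\]
For $a\in\KK$, we use the preceding bound with $\lambda=\pm a_j/2$ and find that
\[
\PP\Bigl(\Bigl|\sum_ja_j\langle u,A_ju\rangle\Bigr|\ge14s\Bigr)\le2e^{N/4-7N}.
\]

By the usual volume argument \cite[Chapter 4]{Ver}, the unit sphere of $\HH$ has a $1/4$-net with at most $9^{2N}$ points, and $\KK$ is covered by at most $5^N$ translates of $\frac12\KK$ with centers in $\KK$. Since $2\cdot405^Ne^{-27N/4}<1$, there is a choice of projections for which $|\sum_ja_j\langle u,A_ju\rangle|<14s$ for all $u$ and $a$ in these two nets. Passing from each net to the whole set costs a factor $2$, and so
\begin{equation}\label{net}
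\Bigl\|\sum_ja_jA_j\Bigr\|\le56s\qquad\text{for all }a\in\KK.
\end{equation}

Given a state $\sigma$, put $\delta_j=\tr\sigma A_j$, $a_j=\operatorname{sign}(\delta_j)\min(|\delta_j|,1)$, and $S=\sum_j\varphi(\delta_j)$. Then $\sum_ja_j\delta_j=S$ and $\sum_ja_j^2\le S$. If $S\le s$, we are done. Otherwise $(s/S)^{1/2}a$ belongs to $\KK$, and \eqref{net} yields $(sS)^{1/2}\le56s$.
\end{proof}

\begin{lemma}\label{martingale}
Let $\delta_1,\dots,\delta_T\ge-1$ be a martingale difference sequence, and set $h=\E\sum_t\varphi(\delta_t)$. Then
\[
\E\Bigl(1-\prod_{t=1}^T(1+\delta_t)\Bigr)_+\le\sqrt h+6h.
\]
\end{lemma}

\begin{proof}
We have the pointwise inequality
\[
\Bigl(1-\prod_t(1+\delta_t)\Bigr)_+\le\Bigl|\sum_t\delta_t\Bigr|+4\sum_t\varphi(\delta_t).
\]
If some $|\delta_t|$ exceeds $1/2$, then this is clear because the right-hand side exceeds $1$. In the opposite case, it follows from $1-x\le-\log x$ and $\log(1+\delta_t)\ge\delta_t-\delta_t^2$.

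Now split $\delta_t$ into its parts on $\{|\delta_t|\le1\}$ and $\{|\delta_t|>1\}$, and subtract from each part its conditional expectation given the past. The sum of the first parts has $L^2$ norm at most $\sqrt h$, by orthogonality, and the sum of the second parts has $L^1$ norm at most $2h$. Hence $\E|\sum_t\delta_t|\le\sqrt h+2h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Fix the projections from Lemma~\ref{list} and a protocol using $T$ copies. Any measurement on $\HH$ can be written as $N\sigma_\omega\,d\nu(\omega)$, where each $\sigma_\omega$ is a state and $\nu$ is the law of the outcome on $I/N$. On $P_j/r$, the outcome has density $1+\tr\sigma_\omega A_j$ with respect to $\nu$.

Let $\sigma_t$ be the state attached in this way to the $t$th outcome, and put $\delta_{j,t}=\tr\sigma_tA_j$. All expectations below refer to the protocol run on $I/N$. The transcript on $P_j/r$, including the internal randomness, has density
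\[
L_j=\prod_{t=1}^T(1+\delta_{j,t})
\]
with respect to the transcript on $I/N$. Moreover, $(\delta_{j,t})_t$ is a martingale difference sequence, since $\int\sigma_\omega\,d\nu=I/N$ and $\tr A_j=0$. By Lemma~\ref{list}, the numbers $h_j=\E\sum_t\varphi(\delta_{j,t})$ add up to at most $56^2sT$. So there is a $j$ with $h_j\le56^2T/r$.

If the protocol distinguishes $I/N$ from $P_j/r$, then the total variation distance $\E(1-L_j)_+$ between the two transcripts is at least $1/3$. Lemma~\ref{martingale} then forces $h_j\ge1/36$, whence $T\ge r/(36\cdot56^2)$.
\end{proof}

The linear growth of $\varphi$ is essential in this proof. For $\sigma=P_j/r$, the single term $(\tr\sigma A_j)^2$ equals $(s-1)^2$. A pointwise bound on second moments would therefore give no more than the exponent $1-2/k$ in Theorem~\ref{main}.

\section{Proof of Theorem~\ref{estimate}}

We need the following inequality for matrix series \cite[Theorems 4.1.1 and 4.6.1]{Tropp}.

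\begin{lemma}\label{series}
Let $H_\alpha$ be Hermitian $D\times D$ matrices and set $v=\|\sum_\alpha H_\alpha^2\|$. If the $z_\alpha$ are independent standard normal variables, or independent random signs, then
\[
\PP\Bigl(\Bigl\|\sum_\alpha z_\alpha H_\alpha\Bigr\|\ge t\Bigr)\le2De^{-t^2/(2v)}\qquad(t>0).
\]
\end{lemma}

Integration gives $\E\|\sum_\alpha z_\alpha H_\alpha\|^4\le C(v\log2D)^2$. We use this bound in two ways. First, by symmetrization, independent copies $X_1,\dots,X_n$ of a random Hermitian $D\times D$ matrix $X$ satisfy
\begin{equation}\label{mean}
\E\,\Bigl\|\frac1n\sum_{t=1}^nX_t-\E X\Bigr\|\le C\Bigl(\frac{\log2D}{n}\,\E\|X\|^2\Bigr)^{1/2}.
\end{equation}
Second, if $H$ is a fixed Hermitian operator on at most $k$ slots, then $H[G_i]$ is a Gaussian series with $v\le\theta N\|H\|^2$, by Lemma~\ref{second}. From now on, we take
\[
m=\bigl\lceil N^{1-\frac1{2k-1}}\log N\bigr\rceil\qquad\text{and}\qquad\Lambda=\kappa N^{\frac1{2k-1}}.
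\]
We may choose $\kappa$, depending only on $k$, so large that
\begin{equation}\label{lambda}
1+\theta N\le\Lambda\qquad\text{and}\qquad\E\|H[G_i]\|^4\le\Lambda^2\|H\|^4
\end{equation}
for all such $H$.

A random Hermitian operator $B$ on $j$ slots, $1\le j\le k$, will be called \emph{admissible} if its law is known to the protocol and
\[
\E\|B\|^4\le\Lambda^{2(k-j)}.
\]
By \eqref{kadison} and \eqref{lambda}, admissibility is preserved when we insert a known state, or independent noise $G_S$, in a proper subset of the slots.

The natural estimate of $p_O(\rho)$ uses shadows in $k-1$ slots and a direct measurement in the last one. Its error consists of terms in which some slots hold errors $e_i$ and the others hold $\rho$. We will cancel each of these terms after learning a substitute for the slots that hold $\rho$. The next lemma organizes this recursion. Its expectations include a draw of $B$ that is independent of everything else.

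\begin{lemma}\label{induction}
Let $n$ be a positive integer and put $\Delta=\Lambda^{k-1}(\log N/n)^{1/2}$. Let $B$ be admissible on $\HH^J$, where $|J|=j$. Each of the following can be produced by a single-copy protocol using at most $C_k(m+n)$ copies, with bounds valid for every $\rho$.

\textup{(i)} A state $\sigma$ on $\HH^J$ such that
\[
\E\bigl(\tr B(\sigma-\rho^J)\bigr)^2\le C_k\Delta.
\]

\textup{(ii)} A rule $L$ that computes a Hermitian operator $L(H)$ on $\HH$ from a Hermitian operator $H$ on $\HH^J$ and from shadows $\hat\rho_i$, $i\in J$, taken on further copies, such that
\[
\E\bigl(\tr\rho L(B)-\tr Be_J\bigr)^2\le C_k\Delta
\qquad\text{and}\qquad
\E'L(H)^2\le C_k\Lambda^{j}\|H\|^2I.
\]
Here $H$ is any fixed operator, and $\E'$ is the expectation over these shadows alone.
\end{lemma}

\begin{proof}
We use induction on $j$. Every application of the induction hypothesis is run on new copies. When $j=1$, there are no such applications, and the sums over $S$ below are empty.

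Let $S$ be a nonempty proper subset of $J$ and put $S'=J\setminus S$. We apply (i) to the admissible operator $B[G_S]$ and obtain a state $\sigma_S$ on $\HH^{S'}$. Since $e_S$ is independent of $B$ and $\sigma_S$, inequality \eqref{compare} gives
\[
\E\bigl(\tr B(e_S\otimes(\rho^{S'}-\sigma_S))\bigr)^2
\le\E\bigl(\tr B[G_S](\rho^{S'}-\sigma_S)\bigr)^2\le C_k\Delta.
\]
Conditionally on $\sigma_S$, we next apply (ii) to the admissible operator $B[\sigma_S]$ on $\HH^S$ and obtain a rule $L_S$. We feed it the shadows $\hat\rho_i$, $i\in S$, and set $R_S(H)=L_S(H[\sigma_S])$. By the triangle inequality in $L^2$ and the fact that $|S|\le j-1$, we then have
\begin{equation}\label{mixed}
\E\bigl(\tr\rho R_S(B)-\tr B(e_S\otimes\rho^{S'})\bigr)^2\le C_k\Delta,
\qquad
\E'R_S(H)^2\le C_k\Lambda^{j-1}\|H\|^2I.
\end{equation}

Fix a slot $\ell\in J$ and put $V=J\setminus\{\ell\}$. Expanding $\hat\rho_V=\bigotimes_{i\in V}(\rho+e_i)$, we get the two identities
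\begin{align}
\hat\rho_V\otimes e_\ell&=e_J+\sum_{\ell\in S\subsetneq J}e_S\otimes\rho^{S'},\label{idnoise}\\
\hat\rho_V\otimes\rho&=\rho^J+\sum_{\emptyset\ne S\subset V}e_S\otimes\rho^{S'}.\label{idstate}
\end{align}
To prove (ii), we set
\[
L(H)=\tr(H\hat\rho_J)\,I-H[\hat\rho_V]-\sum_{\ell\in S\subsetneq J}R_S(H).
\]
The first two terms contribute $\tr H(\hat\rho_V\otimes e_\ell)$ to $\tr\rho L(H)$. Hence the first inequality in (ii) follows from \eqref{idnoise} and \eqref{mixed}. The second follows from Lemma~\ref{second}, \eqref{lambda}, and \eqref{mixed}.

We turn to (i). This time we take the shadows $\hat\rho_i$, $i\in V$, which costs $(j-1)m$ copies, and set
\[
R(H)=H[\hat\rho_V]-\sum_{\emptyset\ne S\subset V}R_S(H),\qquad f(H)=\tr\rho R(H).
\]
The same reasoning, with \eqref{idstate} in place of \eqref{idnoise}, shows that
\begin{equation}\label{label}
\E\bigl(f(B)-\tr B\rho^J\bigr)^2\le C_k\Delta,
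\qquad
\E'R(H)^2\le C_k\Lambda^{j-1}\|H\|^2I.
\end{equation}
We draw independent copies $B_1,\dots,B_n$ of $B$. For each $t$, we measure $R(B_t)$ on a new copy of $\rho$ and call the outcome $Y_t$. Put
\[
W=\frac1n\sum_{t=1}^nY_tB_t\qquad\text{and}\qquad\overline W=\E_B\bigl(f(B)B\bigr),
\]
where $\E_B$ is the expectation over $B$ alone. Given the data that determine $R$, the matrices $Y_tB_t$ are independent and identically distributed with mean $\overline W$. By \eqref{label} and admissibility,
\[
\E\|Y_tB_t\|^2\le C_k\Lambda^{j-1}\E\|B\|^4\le C_k\Lambda^{2k-2}.
\]
Applying \eqref{mean} conditionally and then using Jensen's inequality, we arrive at
\begin{equation}\label{W}
\E\|W-\overline W\|\le C_k\Delta.
\end{equation}

The quadratic form $Q(\sigma)=\E_B(\tr B\sigma)^2$ is known to the protocol. We output the state $\sigma$ that minimizes $Q(\sigma)-2\tr W\sigma$, choosing the minimizer of least Hilbert--Schmidt norm if there are several. The function
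\[
F(\sigma)=\E_B\bigl(\tr B\sigma-f(B)\bigr)^2
\]
differs from $Q(\sigma)-2\tr\overline W\sigma$ by a constant. Comparing $\sigma$ with the state $\rho^J$, we therefore find that $F(\sigma)\le F(\rho^J)+4\|W-\overline W\|$. Consequently,
\[
\E_B\bigl(\tr B(\sigma-\rho^J)\bigr)^2\le2F(\sigma)+2F(\rho^J)\le4F(\rho^J)+8\|W-\overline W\|.
\]
Taking expectations and using \eqref{label} and \eqref{W}, we obtain (i).

In either case we have made fewer than $2^{j+1}$ applications of the induction hypothesis and used at most $jm+n$ additional copies. The total is thus at most $C_k(m+n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{estimate}]
The constant operator $B=O$ is admissible on $k$ slots. Part (i) of Lemma~\ref{induction} gives a state $\sigma$, and we output $Z=\tr O\sigma$. The mean square error is at most $C_k\Lambda^{k-1}(\log N/n)^{1/2}$. This is at most $\eps^2$ for some
\[
n\le C_k\eps^{-4}\Lambda^{2k-2}\log N\le C_k\eps^{-4}N^{1-\frac1{2k-1}}\log N,
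\]
and $m$ obeys the same bound.
\end{proof}

The difference between the exponents in Theorems~\ref{upper} and~\ref{estimate} arises in the least squares step, which uses about $\Lambda^{2k-2}$ measurements where the test needs only about $\Lambda^{k-1}$. We do not know whether this loss can be avoided, that is, whether $T^*(k,N)$ also has exponent $1-1/k$.

\end{document}
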